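\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{question}[lemma]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}

\title{A sieve over lines and the number of algebraic points of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

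\begin{document}

\begin{abstract}
We study Schmidt's problem of counting the points of degree $d$ and bounded height in $\PP^n$. Over $\QQ$ we find an asymptotic formula throughout the remaining range $2\le n\le d$. Over an arbitrary number field we find one for all but finitely many pairs $(n,d)$ with $d\ge 3$. When $n<d$, almost every point lies on a rational line. The method adapts Bruce and Erman's sieve over subvarieties: lines give the main term, and the other points are controlled by systems of parameters and uniform lower bounds for Hilbert functions.
\end{abstract}

\maketitle
\setcounter{section}{1}

Let $K$ be a number field of degree $m$, and let $H$ be the absolute multiplicative Weil height on $\PP^n(\overline K)$, defined with the maximum norm. By Northcott's theorem, only finitely many points have degree $d$ over $K$ and height below a given bound. For a point of degree $d$ we write $M(P)=H(P)^{md}$, and we let $N(B)$ be the number of these points with $M(P)\le B$. Schmidt \cite{Sch93} showed that
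\[
B^{\max\{n,d\}+1}\ll N(B)\ll B^{n+d+3},
\]
and his work raises the following problem.

\begin{question}\label{q:main}
Fix $K$, $n$ and $d$.
\begin{enumerate}
\item Is there an asymptotic formula for $N(B)$?
\item Where in $\PP^n$ do most of the points lie?
\end{enumerate}
\end{question}

Two families of points are easy to count. A fixed extension $L/K$ of degree $d$ contributes $\sim S_L(n)B^{n+1}$ points, where $S_L(n)$ is Schanuel's constant. A fixed line $\ell\subseteq\PP^n$ defined over $K$ contributes $\sim c_\ell B^{d+1}$ points, where $c_\ell>0$ is the product of local volumes given in \eqref{eq:cl}. Our main result says that nothing else contributes.

\begin{thmA}
Let $d\ge3$ and $n\ge1$. Assume that $K=\QQ$, or that $d\ge1000$, or that $n>d$. Then
\[
\lim_{B\to\infty}\frac{N(B)}{B^{\max\{n,d\}+1}}=
\begin{cases}
\sum_\ell c_\ell&\text{if } n<d\\[2pt]
\sum_\ell c_\ell+\sum_L S_L(n)&\text{if } n=d\\[2pt]
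\sum_L S_L(n)&\text{if } n>d.
\end{cases}
\]
Here $\ell$ runs over the lines defined over $K$, and $L$ runs over the subfields of $\overline K$ of degree $d$ over $K$. The series that appear converge.
\end{thmA}

The new part is the range $2\le n\le d$. The case $d=1$ of Question~\ref{q:main} is Schanuel's theorem \cite{Scha}, and the case $n=1$ is due to Masser and Vaaler \cite{MV}. Over $\QQ$, Schmidt \cite{Sch95} settled $d=2$, while Gao \cite{Gao} settled $n>d$ and found the order of magnitude in general. Widmer \cite{Wid} and Guignard \cite{Gui} extended these results to other base fields and to further pairs $(n,d)$. To our knowledge, the range $2\le n\le d$ has remained open apart from some cases of small degree. We include $n>d$ in the statement because our proof covers it at no cost.

Together with the cases $d\le2$, Theorem~A answers Question~\ref{q:main}(1) over $\QQ$.

\begin{cor}
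Let $K=\QQ$. For every $(n,d)\ne(2,2)$ there is a constant $c>0$ such that $N(B)\sim cB^{\max\{n,d\}+1}$.
\end{cor}

In the excluded case Schmidt's formula has an extra factor $\log B$; see Example~\ref{ex:log}. Theorem~A also answers Question~\ref{q:main}(2).

\begin{cor}\label{cor:lines}
Assume the hypotheses of Theorem~A, with $n<d$. The proportion of points that lie on a line defined over $K$ tends to $1$, and the proportion on a given line $\ell$ tends to $c_\ell/\sum_{\ell'}c_{\ell'}$.
\end{cor}

Our approach comes from Bruce and Erman \cite{BE}. They estimate the probability that random forms over a finite field fail to be parameters, and they do so by sieving over subvarieties. Linear spaces give their main term. Subvarieties of large degree are too numerous to list, so they control these with B\'ezout's theorem and a lower bound for Hilbert functions that is uniform in the subvariety.

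We apply this idea to the subvarieties through an algebraic point $P$. We cut $\PP^n$ down to $P$ with a system of parameters of small height, and the Hilbert function of each intermediate variety determines how many choices there are for the next form. As in \cite{BE}, every step but the last is cheap, whatever the intermediate variety is. The last step depends on the degree of a curve through $P$.

\begin{thmB}
Let $n\ge2$ and let $D$ be an integer with $1\le D\le\sqrt d$. Let $N_D(B)$ count the points of degree $d$ with $M(P)\le B$ that lie on no integral curve over $K$ of degree less than $D$. For large $B$,
\[
B^{(d+1)/D}\ll N_D(B)\ll B^{4d/D+(4n-3)\sqrt d+2n}.
\]
\end{thmB}

For fixed $n$, the exponent of $N_D(B)$ thus has order $d/D$.

The main obstacle in Theorem~A is to show that points off a line are rare, which we do in Proposition~\ref{prop:rare}. For $d\ge1000$ this follows from Theorem~B and dimension growth. For $K=\QQ$ and any $d\ge3$, a Hilbert function bound shows that such a point has an unusually small field discriminant. We then apply a theorem of Bhargava, Shankar and Wang \cite{BSW}. Neither argument applies when $K\ne\QQ$ and $d<1000$, so for such $K$ we do not treat the finitely many pairs with $n\le d<1000$.

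Several other ideas are borrowed. Sorting points by the successive minima of an ideal, and recovering the field from a short primitive element, go back to Schmidt, Gao and Widmer, and \S\ref{sec:geometric} is a version of their method. Couveignes \cite{Cou} used isolated zeros of equations of small height to count number fields. Corollary~\ref{cor:disc} refines an inequality of Silverman \cite{Sil}.

Here is the plan. \S\ref{sec:background} collects the results we quote, and \S\ref{sec:hilbert} gives the bounds for Hilbert functions. \S\ref{sec:parameters} proves Theorem~B and Proposition~\ref{prop:rare}. \S\ref{sec:geometric} analyzes the lattice attached to a point, and \S\ref{sec:proof} proves Theorem~A. \S\ref{sec:examples} gives examples.

\section{Background}\label{sec:background}

Implied constants depend only on $K,n,d$, unless a subscript says otherwise. The letter $L$ denotes an extension of $K$ of degree $d$, and $\Delta_L$ is the absolute value of its discriminant over $\QQ$. We let $\tau$ run over the $m$ complex embeddings of $K$, and $\sigma$ over the $md$ complex embeddings of $L$. If $P=(x_0:\dots:x_n)$ with $x_i\in L=K(P)$, then
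\begin{equation}\label{eq:height}
M(P)=\Nm(\fa)^{-1}\prod_\sigma\rho_\sigma,\qquad\text{where } \fa=\sum_i x_i\cO_L\ \text{ and }\ \rho_\sigma=\max_i|\sigma x_i|.
\end{equation}

\begin{lemma}\label{lem:minima}
Let $\fa$ be a nonzero fractional ideal of $L$, and let $\rho_\sigma=\rho_{\bar\sigma}>0$. Set $\|y\|=\max_\sigma|\sigma y|/\rho_\sigma$ and $\mu=\Nm(\fa)^{-1}\prod\rho_\sigma$. For $1\le i\le d$, let $\lambda_i$ be the least $\lambda$ such that $\fa$ contains $i$ elements of norm at most $\lambda$ that are linearly independent over $K$. Then:
\begin{enumerate}
\item $\lambda_1\ge\mu^{-1/md}$;
\item $(\lambda_1\cdots\lambda_d)^m\asymp\sqrt{\Delta_L}/\mu$;
\item $\#\{y\in\fa:\|y\|\le R\}\ll\prod_i\max\{1,R/\lambda_i\}^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $|\Nm_{L/\QQ}(y)|\ge\Nm(\fa)$ for nonzero $y\in\fa$. Let $\lambda'_1,\dots,\lambda'_{md}$ be the ordinary successive minima. Multiplying by an integral basis of $K$ shows that $\lambda_i\le\lambda'_{m(i-1)+1}\le\lambda'_{mi}\ll\lambda_i$. Thus (2) is Minkowski's second theorem, and (3) is the standard bound for lattice points in terms of successive minima \cite{Henk}.
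\end{proof}

The lemma also applies with $L=K$. In particular, for positive numbers $t_\tau=t_{\bar\tau}$ and any $z_\tau\in\CC$,
\begin{equation}\label{eq:box}
\#\{a\in\cO_K:|\tau a-z_\tau|\le t_\tau\text{ for all }\tau\}\ll1+\prod_\tau t_\tau.
\end{equation}

\begin{lemma}\label{lem:divisors}
Consider pairs $(\fc,k)$, where $\fc$ is a nonzero ideal of $\cO_L$ and $k=(k_\sigma)$ is a tuple of nonnegative integers. Define the weight of the pair to be $\lfloor\log_2\Nm(\fc)\rfloor+\sum k_\sigma$. There are $O(2^{5w/4})$ pairs of weight at most $w$, uniformly in $L$.
\end{lemma}

\begin{proof}
The number of ideals of norm $t$ is at most the number of ordered factorizations of $t$ into $md$ factors, which is $O(t^{1/8})$. There are at most $(w+1)^{md}$ choices for $k$.
\end{proof}

We next state the counting results that we quote. The \emph{relative height} of a point with coordinates in a number field $F$ is $H^{[F:\QQ]}$. For a place $\nu$ of $K$, we write $m_\nu$ for the local degree, and we let $|\cdot|_\nu$ extend the usual or the $p$-adic absolute value of $\QQ$.

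\begin{thm}\label{thm:quoted}\
\begin{enumerate}
\item \emph{(Schanuel \cite{Scha}.)} The number of points of $\PP^n(F)$ of relative height at most $B$ is asymptotic to $S_F(n)B^{n+1}$, where, in the usual notation,
\[
S_F(n)=\frac{h_FR_F}{w_F\,\zeta_F(n+1)}\left(\frac{2^{r_1}(2\pi)^{r_2}}{\sqrt{\Delta_F}}\right)^{n+1}(n+1)^{r_1+r_2-1}.
\]
\item \emph{(Peyre \cite{Pey}.)} For each place $\nu$, let $\phi_\nu$ be a continuous function on $K_\nu^{d+1}$, positive away from $0$, with $\phi_\nu(tx)=|t|_\nu\phi_\nu(x)$. For finite $\nu$, assume that $\phi_\nu$ is the maximum norm in some basis, and that this basis is the standard one for almost all $\nu$. Let $V_\nu$ be the Haar measure of $\{\phi_\nu\le1\}$ divided by that of the standard unit cube $\{\max|x_i|_\nu\le1\}$. The number of $x\in\PP^d(K)$ with $\prod\phi_\nu(x)^{m_\nu}\le B$ is asymptotic to $S_K(d)(\prod V_\nu)B^{d+1}$.
\item \emph{(Hilbert irreducibility \cite{Ser}.)} Among the binary forms of degree $d$ over $K$ with relative height at most $B$, counted up to scalars, only $o(B^{d+1})$ fail to be irreducible with Galois group $S_d$.
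\item \emph{(Schmidt \cite{SchF}.)} There are $O(Y^{(d+2)/4})$ fields $L$ with $\Delta_L\le Y$.
\item \emph{(Dimension growth; Paredes--Sasyk \cite{PS}.)} A geometrically integral variety $W\subseteq\PP^r_K$ of degree $\delta\ge6$ has $O_{K,r,\delta,\epsilon}(B^{\dim W+\epsilon})$ $K$-points of relative height at most $B$. The constant does not otherwise depend on $W$.
\item \emph{(Bhargava--Shankar--Wang \cite{BSW}.)} Let $d\ge3$ and $\epsilon>0$. There is a $Y$ with the following property for all large $A$. Among the integral binary forms of degree $d$ with coefficients in $[-A,A]$, at most $\epsilon A^{d+1}$ have discriminant divisible by the square of a prime $p>Y$.
\end{enumerate}
\end{thm}

In (6), the tail estimates of \cite{BSW} treat the primes $p>A^{1/2}$. The smaller primes are handled by counting residues modulo $p^2$, where the condition has density $O(p^{-2})$.

We can now define the contribution of a line. Let $\ell$ be spanned by $\mathbf p,\mathbf q\in K^{n+1}$. Given a binary form $F$ of degree $d$ over $K_\nu$, factor it over $\overline{K_\nu}$ as $\prod_i(y_iU-x_iV)$, and set
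\[
\phi_{\ell,\nu}(F)=\prod_{i=1}^d\|x_i\mathbf p+y_i\mathbf q\|_\nu,
\]
where $\|\cdot\|_\nu$ is the maximum norm. These functions satisfy the hypotheses of Theorem~\ref{thm:quoted}(2). At finite places this is Gauss's lemma, and at infinite places it follows from the continuity of roots. Let $V_{\ell,\nu}$ be the resulting volumes, and define
\begin{equation}\label{eq:cl}
c_\ell=d\,S_K(d)\prod_\nu V_{\ell,\nu}.
\end{equation}

\begin{lemma}\label{lem:line}
The number of points $P\in\ell$ of degree $d$ with $M(P)\le B$ is asymptotic to $c_\ell B^{d+1}$.
\end{lemma}

\begin{proof}
An irreducible form $F$ over $K$, taken up to scalars, corresponds to $d$ conjugate points of $\ell$. Each of them has $M(P)=\prod\phi_{\ell,\nu}(F)^{m_\nu}$. Now apply Theorem~\ref{thm:quoted}(2) and (3).
\end{proof}

\section{Uniform lower bounds for Hilbert functions}\label{sec:hilbert}

Write $h_Z$ for the Hilbert function of an integral closed subscheme $Z\subseteq\PP^n_K$. The varieties that we meet vary with the point being counted, so we need bounds that do not involve their equations. Parts (1) and (2) below are standard, and they are forms of \cite[Lemma~3.1]{BE}.

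\begin{lemma}\label{lem:hilbert}\
\begin{enumerate}
\item If $\dim Z\ge2$, then $h_Z(t)\ge\binom{t+2}2$ for all $t\ge0$.
\item If $Z$ is a curve of degree at least $D$, then $h_Z(t)\ge Dt-D^2/2$ for all $t\ge D$.
\item If $Z$ is a closed point of degree $d$ that lies on no line over $K$, then $h_Z(t)\ge\min\{d,t+2\}$ for all $t\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), a linear Noether normalization gives three linear forms that are algebraically independent on $Z$.

For (2), a general hyperplane section of $Z$ consists of at least $D$ distinct geometric points. Hence $h_Z(i)-h_Z(i-1)\ge\min\{i+1,D\}$, and we sum over $0\le i\le t$.

For (3), scale the coordinates of the point so that one of them is $1$, and let $E\subseteq L$ be their $K$-span. Then $h_Z(t)=\dim_KE^t$, where $E^t$ is spanned by the products of $t$ elements of $E$. We have $\dim E\ge3$ and $E^t\subseteq E^{t+1}$. If $E^t=E^{t+1}$, then $E^t$ is stable under multiplication by $E$, so it contains $K[E]=L$. The dimension therefore increases strictly until it reaches $d$.
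\end{proof}

A point on a line has Hilbert function $\min\{d,t+1\}$. The extra $1$ in part (3) lowers the exponent in Silverman's discriminant bound from $2(d-1)$ to $2(d-2)$.

\begin{cor}\label{cor:disc}
Let $K=\QQ$, and let $P$ be a point of degree $d\ge3$ that lies on no rational line. Then $\Delta_{\QQ(P)}\le d^dM(P)^{2(d-2)}$.
\end{cor}

\begin{proof}
Put $t=d-2$. By Lemma~\ref{lem:hilbert}(3), there are $d$ monomials of degree $t$ whose values $z_1,\dots,z_d\in\fa^t$ at $P$ are linearly independent over $\QQ$. Hadamard's inequality gives
\[
\Nm(\fa)^t\sqrt{\Delta_{\QQ(P)}}\le|\det(\sigma z_i)|\le d^{d/2}\prod_\sigma\rho_\sigma^t.\qedhere
\]
\end{proof}

\section{Systems of parameters: Proof of Theorem B}\label{sec:parameters}

We begin with a form of Siegel's lemma.

\begin{lemma}\label{lem:siegel}
Fix $2d$ distinct monomials of degree $b$. For $B\ge1$ there is a set of $O_b(B^{2b})$ nonzero $K$-linear combinations of them such that every point of degree $d$ with $M(P)\le B$ is a zero of one of these forms.
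\end{lemma}

\begin{proof}
Fix an integral basis of $K$. Consider the $(R+1)^{2md}$ combinations whose coefficients lie in $\cO_K$ and have coordinates in $[0,R]$. With the notation of \eqref{eq:height}, their values at $(x_0,\dots,x_n)$ lie in $\fa^b$ and satisfy $|\sigma(\cdot)|\ll R\rho_\sigma^b$. By Lemma~\ref{lem:minima}(1) and (3), there are $O(R^{md}B^b)$ possible values. If $R$ is a large constant times $B^{b/md}$, then two combinations take the same value. Their difference vanishes at $P$, and there are $O(R^{2md})=O(B^{2b})$ possible differences.
\end{proof}

\begin{proof}[Proof of Theorem B]
Set $b=\lceil2\sqrt d\,\rceil$ and $b'=\lceil2d/D+D/2\rceil$, and note that $b'\ge D$. By Lemma~\ref{lem:hilbert}, we have $h_Z(b)\ge2d$ if $\dim Z\ge2$, and $h_Z(b')\ge2d$ if $Z$ is a curve of degree at least $D$. For each such $Z$, fix $2d$ monomials of the relevant degree that are linearly independent on $Z$.

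Let $P$ be counted by $N_D(B)$. We construct integral subschemes
\[
\PP^n=Z_0\supset Z_1\supset\dots\supset Z_n
\]
through $P$, with $\dim Z_i=n-i$. Suppose that $Z_i$ is given and $i<n$. If $i=n-1$, then $\deg Z_i\ge D$ by the assumption on $P$. In every case we can therefore apply Lemma~\ref{lem:siegel} to the monomials fixed for $Z_i$. This yields a form $g$ that vanishes at $P$. Since the monomials are independent on $Z_i$, the form $g$ is a parameter on $Z_i$. We let $Z_{i+1}$ be a component of $Z_i\cap V(g)$ through $P$.

Given $Z_i$, there are $O(B^{2b})$ choices for $g$ if $i<n-1$, and $O(B^{2b'})$ choices if $i=n-1$. By B\'ezout's theorem \cite[Example~12.3.1]{Ful}, there are at most $b^{n-1}b'$ choices for the component. The last scheme $Z_n$ determines $P$ up to conjugation. The upper bound follows, because
\[
2(n-1)b+2b'\le2(n-1)(2\sqrt d+1)+4d/D+D+2\le4d/D+(4n-3)\sqrt d+2n.
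\]

For the lower bound, take $P=(1:t:t^D:0:\dots:0)$ with $t$ of degree $d$. Then $H(P)=H(t)^D$, so Lemma~\ref{lem:line} gives $\gg B^{(d+1)/D}$ such points. They lie on an integral curve of degree $D$. An integral curve of smaller degree meets it in at most $D(D-1)<d$ geometric points, and so cannot contain $P$.
\end{proof}

Let $\mathcal E(B)$ be the set of $\alpha\in\overline K$ of degree $d$ for which there is some $\beta\in K(\alpha)$ with
\[
\beta\notin K+K\alpha\qquad\text{and}\qquad M(1:\alpha:\beta)\le B.
\]
Each $\alpha\in\mathcal E(B)$ has $M(1:\alpha)\le B$, so $\#\mathcal E(B)\ll B^{d+1}$. We need slightly more than this.

\begin{prop}\label{prop:rare}
Let $d\ge3$. If $K=\QQ$ or $d\ge1000$, then $\#\mathcal E(B)=o(B^{d+1})$.
\end{prop}

\begin{proof}
Write $P=(1:\alpha:\beta)$ and $L=K(\alpha)$. The point $P$ lies on no line over $K$.

\emph{The case $d\ge1000$.} By Theorem~\ref{thm:quoted}(3), we may assume that $\alpha$ has Galois group $S_d$, so that $L/K$ has no intermediate field. Apply Theorem~B with $n=2$ and $D=5$. Since $4d/5+5\sqrt d+4<d$, the points on no curve of degree at most $4$ number $O(B^d)$.

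Now suppose that $P$ lies on an integral plane curve $Z$ of degree $\delta\in\{2,3,4\}$. We first count the possible curves. Since $d>\delta^2$, B\'ezout's theorem shows that the equation of $Z$ is, up to scalars, the only form of degree $\delta$ that vanishes at the conjugates of $P$. It has $r=\binom{\delta+2}2\le15$ coefficients. These are the maximal minors of an $(r-1)\times r$ matrix whose rows list the monomials of degree $\delta$ at certain conjugates of $P$. The equation thus has absolute height $\ll H(P)^{\delta(r-1)}\le H(P)^{56}$, and relative height $\ll B^{56/d}$. By Schanuel's theorem, there are $O(B^{840/d})$ possibilities for $Z$.

The curve $Z$ is geometrically integral. Indeed, it has at most $6$ singular points, so $P$ lies on exactly one geometric component. The field of definition of that component lies in $L$ and has degree at most $4$ over $K$. It must therefore equal $K$.

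Identify points of $\PP^2$ with linear forms, and let $W$ be the image of $Z^d$ under multiplication, inside the projective space of ternary forms of degree $d$. The map $Z^d\to W$ is finite of degree $d!$, and it pulls $\cO(1)$ back to $\cO(1,\dots,1)$. Hence $W$ is geometrically integral, of dimension $d$ and degree $\delta^d$. The product of the conjugates of $P$ is a $K$-point of $W$ of relative height $\ll B$, and it determines $P$ up to conjugation. By Theorem~\ref{thm:quoted}(5), each curve $Z$ carries $O(B^{d+1/10})$ of our points, uniformly in $Z$. The total is $O(B^{d+1/10+840/d})=o(B^{d+1})$.

\emph{The case $K=\QQ$.} Let $f\in\ZZ[x]$ be the primitive minimal polynomial of $\alpha$. Its coefficients are at most $A=2^dB$ in absolute value. We have $|\disc f|=I^2\Delta_L$ for a positive integer $I$, since $\disc f$ is the discriminant of an order of $L$ \cite{BM}. Corollary~\ref{cor:disc} gives $\Delta_L\ll A^{2d-4}$.

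Fix $\epsilon>0$. The discriminant is homogeneous of degree $2d-2$, and its zero set has measure zero both in $\RR^{d+1}$ and in each $\ZZ_p^{d+1}$. We can therefore choose constants $c>0$, $Y$ and $e$, in this order, so that for large $A$ each of the following conditions holds for at most $\epsilon A^{d+1}$ polynomials with coefficients in $[-A,A]$:
\begin{enumerate}
\item $|\disc f|<cA^{2d-2}$;
\item $p^2\mid\disc f$ for some prime $p>Y$;
\item $p^e\mid\disc f$ for some prime $p\le Y$.
\end{enumerate}
For (2) we use Theorem~\ref{thm:quoted}(6). If our polynomial fails (1), then $I\gg\sqrt c\,A$. If it fails (2) and (3), then $I\le\prod_{p\le Y}p^e$. These bounds are incompatible for large $A$, so at least one of the three conditions holds. Thus $\#\mathcal E(B)\le3d\epsilon A^{d+1}$ for large $B$.
\end{proof}

\section{Geometric Analysis}\label{sec:geometric}

In this section we encode a point by a primitive element of its field, together with some lattice data. The aim is to show that very skew lattices contribute little to $N(B)$.

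Let $P$ have degree $d\ge3$ and $M(P)\le B$. Apply Lemma~\ref{lem:minima} to the data in \eqref{eq:height}, and choose $K$-independent elements $y_1,\dots,y_d\in\fa$ with $\|y_i\|=\lambda_i$. We rescale the coordinates of $P$ so that $y_1=1$; this does not change the $\lambda_i$. Define
\[
j=\#\{i:\lambda_i\le1\}\qquad\text{and}\qquad\Theta(P)=(\lambda_1\cdots\lambda_j)^{-m}.
\]
The coordinates $x_i$ have norm at most $1$, so they lie in the $K$-span of $y_1,\dots,y_j$. Hence $j\ge2$ and $K(y_1,\dots,y_j)=L$.

\begin{lemma}\label{lem:share}
There are $O(\Theta(P)^{n+1})$ points that have the same ideal $\fa$ as $P$ and the same numbers $\rho_\sigma$ up to a factor of $2$.
\end{lemma}

\begin{proof}
Their coordinates lie in $\fa$ and have norm at most $2$. Apply Lemma~\ref{lem:minima}(3).
\end{proof}

Let $s$ be the least index with $K(y_1,\dots,y_s)=L$, so that $2\le s\le j$. The independent elements $y_1,\dots,y_{s-1}$ lie in a proper subfield of $L$, and therefore $s-1\le d/2$. Define integers $u\ge v\ge0$ by
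\[
u=\lfloor-\log_2\lambda_1\rfloor,\qquad v=\lfloor-\log_2\lambda_s\rfloor.
\]
Then
\begin{equation}\label{eq:theta}
\Theta(P)\ll2^{m((s-1)u+(j-s+1)v)}\le2^{m(d(u+v)/2-(d-j)v)}.
\end{equation}

Some combination $\sum_{i=2}^sc_iy_i$ with integers $0\le c_i<d^2$ generates $L$ over $K$. This is because the product of the differences of its conjugates is a nonzero polynomial in the $c_i$ of degree less than $d^2$. We add to it an element of $\cO_K$ whose coordinates in a fixed integral basis lie in $[0,2^{u-v})$, and we call the result $\alpha$. We choose this element so that
\begin{equation}\label{eq:trace}
\Tr_{L/K}(\alpha)/d\in2^{u-v}\cO_K+O(1),
\end{equation}
where $O(1)$ stands for an element that is bounded in every embedding. Since $2^{u-v}\lambda_1\le2^{-v}$, we have $\|\alpha\|\le C2^{-v}$ for a constant $C$.

The bounds on $\|1\|$ and $\|\alpha\|$ say that
\[
r_\sigma:=\max\{2^u,\ 2^v|\sigma\alpha|/C\}\le\rho_\sigma.
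\]
Put $\fb=\cO_L+\alpha\cO_L\subseteq\fa$, and set
\[
\fc=\fb\fa^{-1},\qquad k_\sigma=\lfloor\log_2(\rho_\sigma/r_\sigma)\rfloor.
\]
Let $w$ be the weight of $(\fc,k)$, as in Lemma~\ref{lem:divisors}. By \eqref{eq:height},
\begin{equation}\label{eq:budget}
\Nm(\fb)^{-1}\prod_\sigma r_\sigma\le B2^{-w}.
\end{equation}
We fix all of these choices once for each $P$. The data $(\alpha,u,v,\fc,k)$ determine $\fa$, and they determine each $\rho_\sigma$ up to a factor of $2$.

\begin{lemma}\label{lem:alpha}
We have $2^{mdu}\ll B$. For given $u,v,w$, the number of $\alpha$ that occur is
\[
\ll(B2^{-w})^{d+1}\,2^{-m(d(d+1)(u+v)/2+u-v)}.
\]
\end{lemma}

\begin{proof}
Let $\sum_{i=0}^d\xi_ix^{d-i}$ be the monic minimal polynomial of $\alpha$ over $K$. By Gauss's lemma its coefficients generate the ideal $\fd=\Nm_{L/K}(\fb)$, which has the same absolute norm as $\fb$. Put $R_\tau=\prod_{\sigma\mid\tau}r_\sigma$. We have $1\le2^{-u}r_\sigma$ and $|\sigma\alpha|\le C2^{-v}r_\sigma$, so
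\[
|\tau\xi_i|\ll R_\tau2^{-(d-i)u-iv}.
\]
By \eqref{eq:budget} and Minkowski's theorem, there is a nonzero $a_0\in\fd^{-1}$ with $|\tau a_0|\ll(B2^{-w})^{1/m}/R_\tau$ for all $\tau$. The elements $a_i=a_0\xi_i$ then lie in $\cO_K$ and satisfy
\[
|\tau a_i|\le A_i:=C'(B2^{-w})^{1/m}2^{-(d-i)u-iv}
\]
for a constant $C'$. Since $a_0\ne0$, we have $1\le A_0\le A_1\le\dots\le A_d$. This gives the first claim. By \eqref{eq:box}, there are $O(A_i^m)$ choices for each $a_i$.

The normalization of the trace reduces the number of choices for $a_1$. Fix $a_0$. Since $\Tr_{L/K}(\alpha)=-a_1/a_0$, condition \eqref{eq:trace} gives some $\kappa\in\cO_K$ with
\[
|\tau(a_1+2^{u-v}da_0\kappa)|\ll|\tau a_0|\qquad\text{for all }\tau.
\]
As $A_1=2^{u-v}A_0$, this forces $|\tau\kappa|\ll A_0/|\tau a_0|$. By \eqref{eq:box}, there are $O(A_0^m/|\Nm a_0|)$ choices for $\kappa$, and for each of them there are $O(|\Nm a_0|)$ choices for $a_1$. So $a_1$ takes $O(A_0^m)=O(2^{-m(u-v)}A_1^m)$ values. Multiplying the counts proves the second claim.
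\end{proof}

\begin{prop}\label{prop:skew}
Fix $j$, and assume that $n<d$ or $j<d$. The number of points with $M(P)\le B$ and given invariants $j,u,v,w$ is
\[
\ll2^{-u-w}B^{\max\{n,d\}+1}.
\]
It is also $O_u(B^{d+1})$.
\end{prop}

\begin{proof}
We choose $\alpha$ by Lemma~\ref{lem:alpha}, then $(\fc,k)$ by Lemma~\ref{lem:divisors}, and then $P$ by Lemma~\ref{lem:share} and \eqref{eq:theta}. This gives the bound $B^{d+1}2^{-w}2^{mG}$, where
\[
G=(n-d)\,d(u+v)/2-(u-v)-(n+1)(d-j)v.
\]
The second claim follows, since $v\le u$. If $n<d$, then $G\le-u$. If $n\ge d$ and $j<d$, then $G\le(n-d)du-u$, and we use $2^{mdu}\ll B$.
\end{proof}

The case $j=d\le n$ is left out above. There we count one field at a time.

\begin{prop}\label{prop:full}
Let $n\ge d\ge3$ and $T\ge1$. The number of points with $M(P)\le B$, $j=d$ and $\Delta_{K(P)}>T$ is $O(T^{-1/8}B^{n+1})$.
\end{prop}

\begin{proof}
Fix $L=K(P)$. Since $1\in\fa$, the ideal $\fc'=\fa^{-1}$ is integral. Put $k'_\sigma=\lfloor\log_2\rho_\sigma\rfloor-u\ge0$, and let $w'$ be the weight of $(\fc',k')$. Then $M(P)\asymp2^{w'+mdu}$. By Lemma~\ref{lem:minima}(2),
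\[
2^{-mdu}\ll\lambda_1^{md}\le\Theta(P)^{-1}\asymp\sqrt{\Delta_L}/M(P).
\]
Hence $2^{w'}\ll\sqrt{\Delta_L}$, and Lemma~\ref{lem:divisors} leaves $O(\Delta_L^{5/8})$ choices for $(\fc',k')$.

Given this pair and $u$, Lemma~\ref{lem:share} leaves $O((2^{w'+mdu}/\sqrt{\Delta_L})^{n+1})$ points. We sum this geometric progression over the $u$ with $2^{w'+mdu}\le B$. In all, $L$ contributes $O(\Delta_L^{1/8-n/2}B^{n+1})$ points. Finally we sum over $\Delta_L>T$, using Theorem~\ref{thm:quoted}(4) and the inequality
\[
(d+2)/4+1/8-n/2\le-1/8.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:finite}
For each $T$, the points with $j=2$ and $u\le T$ lie on a finite set of lines over $K$ that does not depend on $B$.
\end{lemma}

\begin{proof}
Let $\omega_1,\dots,\omega_m$ be an integral basis of $K$. The lattice $\Gamma=\fa\cap(Ky_1+Ky_2)$ has rank $2m$. It contains the vectors $x_i$, $\omega_ly_1$ and $\omega_ly_2$, all of norm $O(1)$. Its nonzero vectors have norm greater than $2^{-T-1}$. By Minkowski's theorem, the unit ball in $\Gamma\otimes\RR$ has volume $O_T(1)$ times the covolume of $\Gamma$.

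It follows that any $2m$ of the listed vectors have determinant $O_T(1)$ with respect to a basis of $\Gamma$, and this determinant is an integer. By Cramer's rule, $x_i=p_iy_1+q_iy_2$, where $p_i$ and $q_i$ lie in a finite subset of $K$ depending only on $T$. The vectors $(p_i)$ and $(q_i)$ are independent because $P$ has degree greater than $1$. They span a line through $P$.
\end{proof}

\section{The sieve: Proof of Theorem A}\label{sec:proof}

\begin{proof}[Proof of Theorem A]
Put $\gamma=\max\{n,d\}+1$. Let $\mathfrak S\in(0,\infty]$ be the value of the right-hand side in Theorem~A.

We first prove the lower bound. A line contributes $\sim c_\ell B^{d+1}$ points by Lemma~\ref{lem:line}. A field $L$ contributes $\sim S_L(n)B^{n+1}$ points by Schanuel's theorem, since its proper subfields account for only $O_L(B^{(n+1)/2})$ points. Two lines over $K$ share no point of degree $d$. A fixed line and a fixed field share $O_{\ell,L}(B^2)$ points. Taking larger and larger finite sets of lines and fields, we obtain
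\[
\liminf_{B\to\infty}N(B)/B^\gamma\ge\mathfrak S.
\]

For the upper bound we fix $T\ge1$. When $n\ge d$, we first remove the points with $j=d$. Finitely many fields have $\Delta_L\le T$, so Proposition~\ref{prop:full} and Schanuel's theorem bound the number of these points by
\[
\Bigl(\sum_{\Delta_L\le T}S_L(n)+O(T^{-1/8})+o(1)\Bigr)B^{n+1}.
\]
Proposition~\ref{prop:skew} applies to all the remaining points. We divide them into three classes.

\emph{Low range: $u,w\le T$ and $j=2$.} By Lemma~\ref{lem:finite}, these points lie on a finite set $\mathcal L_T$ of lines. By Lemma~\ref{lem:line}, their number is at most
\[
\Bigl(\sum_{\ell\in\mathcal L_T}c_\ell+o(1)\Bigr)B^{d+1}.
\]
This is $o(B^\gamma)$ when $n>d$.

\emph{Medium range: $u,w\le T$ and $j\ge3$.} If $n>d$, then Proposition~\ref{prop:skew} bounds the number of these points by $O_T(B^{d+1})=o(B^\gamma)$. Suppose that $n\le d$. One of $y_1,\dots,y_j$ lies outside $K+K\alpha$; call it $\beta$. The elements $1,\alpha,\beta$ lie in $\fa$ and have norm $O(1)$, so $M(1:\alpha:\beta)\ll B$. By Proposition~\ref{prop:rare}, there are $o(B^{d+1})$ possibilities for $\alpha$. For each of them there are $O_T(1)$ choices for $(u,v,\fc,k)$. For each such choice, Lemma~\ref{lem:share} and \eqref{eq:theta} leave $O_T(1)$ points. This range therefore contributes $o(B^\gamma)$.

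\emph{High range: $\max\{u,w\}>T$.} Since $0\le v\le u$, Proposition~\ref{prop:skew} bounds the number of these points by a constant times
\[
B^\gamma\sum_{\max\{u,w\}>T}(u+1)2^{-u-w}\ll2^{-T/2}B^\gamma.
\]

Adding the contributions, we find that $\limsup N(B)/B^\gamma$ is at most a finite partial sum of $\mathfrak S$ plus $O(T^{-1/8})$. In particular it is finite, so $\mathfrak S<\infty$ by the lower bound. Letting $T\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lines}]
By Theorem~A and Lemma~\ref{lem:line}, the line $\ell$ carries a limiting proportion $c_\ell/\sum c_{\ell'}$ of the points. Distinct lines carry disjoint sets of points, and these proportions add up to $1$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
Let $K=\QQ$, and let $\mathbf p,\mathbf q$ be a basis for the integer vectors spanning $\ell$. The finite places then contribute $1$ to \eqref{eq:cl}, and
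\[
c_\ell=\frac{d}{2\zeta(d+1)}\operatorname{vol}\{F\in\RR^{d+1}:\phi_{\ell,\infty}(F)\le1\}.
\]
Consider quartic points in $\PP^2$. On each of the nine lines $x_i=0$ and $x_i=\pm x_{i'}$, the function $\phi_{\ell,\infty}$ is the Mahler measure. Its unit ball has volume $640/27$ \cite{CV}. Each of these lines thus contributes $1280/(27\zeta(5))$ to the coefficient of $B^5$.
\end{example}

\begin{example}\label{ex:log}
Let $K=\QQ$ and $n=2$. Computing with a reduced basis $\mathbf p,\mathbf q$ shows that $c_\ell\asymp H(\ell)^{-d(d+1)/2}$, where $H(\ell)$ is the height of $\ell$ in the dual plane. There are $\asymp T^3$ lines of height at most $T$. Hence $\sum c_\ell$ converges for $d\ge3$ and diverges logarithmically for $d=2$. This agrees with the order $B^3\log B$ that Schmidt found for quadratic points in the plane.
\end{example}

\begin{example}
The statistics of Galois groups change at $n=d$. Let $K=\QQ$ and $d\ge3$. If $n<d$, then almost every point has Galois group $S_d$, by Corollary~\ref{cor:lines} and Hilbert irreducibility on each line. If $n\ge d$, then every field of degree $d$ carries a positive proportion of the points. For instance, cyclic cubic points have density zero among the cubic points of $\PP^2$, and they have positive density among the cubic points of $\PP^3$.
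\end{example}

\end{document}
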